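\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\e}{\epsilon}
\newcommand{\del}{\partial}
\newcommand{\calM}{{\mathcal M}}
\newcommand{\calX}{{\mathcal X}}
\newcommand{\calF}{{\mathcal F}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\vol}{\mathrm{vol}\,}

\title{Ricci flow on open three-manifolds with hyperbolic pieces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be an orientable cusped hyperbolic three-manifold of finite volume, and let $g_0$ be any complete metric on $M$, with no assumption on its curvature, volume or asymptotics. We prove that $g_0$ is the initial value of a Ricci flow through singularities which exists for all time, and for which $g(t)/4t$ converges to the hyperbolic metric in the pointed smooth topology. More generally, on any open irreducible orientable three-manifold, the flow from any complete metric converges in this sense to each finite volume hyperbolic piece.
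\end{abstract}

\section{Introduction}
When a manifold carries a complete hyperbolic metric of finite volume, one expects the Ricci flow to find it. For open surfaces this is now understood. Ji, Mazzeo and Sesum \cite{JMS} proved convergence when the initial metric is asymptotic to a hyperbolic cusp on each end, and asked how far this hypothesis could be relaxed. Giesen and Topping \cite{GT} then removed every hypothesis at infinity other than the conformal type.

In dimension three the closed case is due to Hamilton \cite{Ha} and Perelman \cite{Pe2}. On manifolds with cusps, the known results assume that the ends already resemble cusps. Bamler \cite{Ba1} treats $C^0$-small perturbations of the hyperbolic metric, in all dimensions $n\geq 3$. Bessi\`eres, Besson and Maillot \cite{BBM} allow any metric which is asymptotic to a scaled cusp on each end, and Jiang and Vargas Pallete \cite{JV} weaken the regularity of these asymptotics. All of these initial metrics have finite volume. This matters, because the Hamilton--Perelman analysis rests on the monotonicity of the rescaled total volume. The purpose of this paper is to remove all assumptions on the initial metric except completeness.

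We first describe the setting. Throughout, $M$ is an open, connected, oriented, irreducible three-manifold, possibly of infinite topological type, and $g_0$ is a smooth complete metric on $M$. A \emph{hyperbolic piece} is a compact $\pi_1$-injective submanifold $N\subset M$ which is diffeomorphic to a core of a complete finite volume manifold $(H,g_H)$ of curvature $-1$. A core is the complement of standard neighbourhoods of the cusps, and we identify $N$ with such a subset of $H$.

The equation $\del_t g=-2\Ric$ need not have a smooth complete solution for any time, since $g_0$ may contain arbitrarily thin necks. We therefore work with the generalized singular Ricci flows of Lai \cite{La}, which are limits of the singular Ricci flows of closed manifolds constructed by Kleiner and Lott \cite{KL2}. A \emph{closing sequence} consists of an exhaustion of $M$ by compact domains $M_j$, closed oriented irreducible Riemannian manifolds $X_j$ containing $(M_j,g_0)$ isometrically, and continuous maps
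\[
p_j:X_j\longrightarrow M,\qquad p_j|_{M_j}=\mathrm{id}.
\]
Such sequences exist whenever $M$ has a hyperbolic piece (Lemma~\ref{le:closing}); if $M=H$ one simply doubles $M_j$. By \cite[Theorem 1.2]{La}, a subsequence of the singular Ricci flows of the $X_j$ converges, and we call any such limit $\calM$ a \emph{Ricci flow of} $(M,g_0)$. It is a smooth four-manifold with time slices $(\calM_t,g(t))$ and a time vector field $\del_t$, such that $\mathcal L_{\del_t}g=-2\Ric$ and $\calM_0=(M,g_0)$. A point $x$ \emph{survives} until time $t$ if its worldline, the trajectory of $\del_t$ through $x$, reaches $\calM_t$. We then write $x(t)$ for its position.

Lai's theorem says nothing about how long $\calM$ lasts, and this is our first result.

\begin{theorem}\label{th:exist}
Let $N\subset M$ be a hyperbolic piece and $\calM$ a Ricci flow of $(M,g_0)$. Then for every $t>0$ some point of $N$ survives until time $t$. In particular, $\calM$ exists for all time.
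\end{theorem}

The main theorem describes the flow for large times.

\begin{theorem}\label{th:main}
In the same situation there are cores $H_t$, $t\geq t_0$, which exhaust $H$, and a smooth family of embeddings $\phi_t:H_t\to\calM_t$, such that
\begin{equation}\label{eq:conv}
\frac{1}{4t}\,\phi_t^*g(t)\to g_H\ \ \mbox{in }C^\infty_{\mathrm{loc}}(H),\qquad
\sqrt t\,|\dot\phi_t|_{g(t)}\to0\ \ \mbox{in }C^0_{\mathrm{loc}}(H)
\end{equation}
as $t\to\infty$, where $\dot\phi_t$ is the velocity relative to $\del_t$. For each loop $c$ in $N$, the loop $\phi_t\circ c$ is freely homotopic in $\calM$ to $c\subset\calM_0$.
\end{theorem}

Taking $M=H$ gives the three-dimensional counterpart of the results for surfaces.

\begin{corollary}
Let $(M,g_H)$ be a noncompact orientable hyperbolic three-manifold of finite volume. Every complete metric on $M$ has a Ricci flow $\calM$. Every such flow exists for all time, and for suitable base points $(\calM_t,g(t)/4t)$ converges smoothly to $(M,g_H)$.
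\end{corollary}

It is essential that $H$ have finite volume. Both $\RR^3$ and $T^2\times\RR$ carry complete hyperbolic metrics, but if $a^2+b^2=2$ and $a\neq b$ then
\[
(1+4t)\,dr^2+(1+4t)^{a(a+b)/2}e^{2ar}dx^2+(1+4t)^{b(a+b)/2}e^{2br}dy^2
\]
is a complete Ricci flow on either of them with no hyperbolic limit. The maps $p_j$ are there to prevent a cusp from being filled in from infinity, as happens in Topping's contracting cusp \cite{To}. Pointed convergence cannot be improved to uniform convergence, even for asymptotically cusped metrics \cite{BBM}. We do not prove that $\calM$ is independent of the closing sequence, nor do we obtain a rate of convergence. As in \cite{GT}, the existence of the hyperbolic metric is an input to the proof.

The main new ingredient is a local replacement for the total volume. In the rescaled metric, we minimize boundary area plus enclosed volume over all maps homotopic to the inclusion of $N$. Because $\del N$ consists of tori, this infimum decreases along the flow, and it is bounded initially by the geometry of $N$ alone. We must also show that the hyperbolic regions which form in $X_j$ do not escape to infinity as $j\to\infty$, and that no new topology arrives from infinity.

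Several older ideas enter the proof. We use Hamilton's computation for minimal surfaces under Ricci flow \cite{Ha}, the Douglas--Courant method for minimizing over surfaces, and Gromov's covering argument \cite{Gr}, which was applied to Ricci flow in \cite{B3MP}. Lemma~\ref{le:loops} adapts to loops the argument by which \cite{KL2} and \cite{La} show that components of time slices never merge.

In \S2 we construct the flow and collect the estimates that we quote. The monotone quantity is the subject of \S3. Theorem~\ref{th:exist} is proved in \S4 and Theorem~\ref{th:main} in \S5.

\section{Construction of the flow}

\begin{lemma}\label{le:closing}
If $M$ has a hyperbolic piece $N$, then it has a closing sequence.
\end{lemma}
\begin{proof}
Exhaust $M$ by compact connected domains $M_j\supset N$ with no relatively compact complementary components. These are irreducible. They are not balls or solid tori, since $\pi_1N$ injects in $\pi_1M_j$. Thus $\del M_j$ contains no spheres, and its tori are incompressible.

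On each boundary component of higher genus, take a pants decomposition by nonseparating curves. The kernel of the map from the first homology of this surface to $H_1(M_j;\mathbb Q)$ is a proper subspace. Since the integral symplectic group is Zariski dense, after applying a mapping class none of the curves lies in this kernel. The pairs of pants are then incompressible.

Double $M_j$ along the tori and the pants, leaving out thin annuli around the curves. The result is irreducible and folds onto $M_j$. Its boundary consists of tori, which are incompressible because it is not a solid torus. The folding map kills one slope on each of them. Attach to each torus the exterior of a nontrivial knot, matching this slope with the longitude. We obtain a closed irreducible manifold $X_j$, and the folding map extends over the knot exteriors through their abelianizations. Finally, extend $g_0|_{M_j}$ arbitrarily to $X_j$.
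\end{proof}

Now fix $N$, a closing sequence and a limit $\calM$. Because of $p_j$, the group $\pi_1N$ injects in $\pi_1X_j$ for large $j$. In particular $X_j$ is aspherical.

The singular Ricci flow of $X_j$ is the limit of Ricci flows with surgery as the cutoff parameter tends to zero \cite{KL2}, \cite{BK}. By a diagonal choice, $\calM$ is therefore the limit of flows with surgery $\calX^j$, starting at $X_j$, whose cutoffs are as fine as we please. We use the following properties of this limit; see \cite[Theorem 1.2, Lemma 3.1 and \S7]{La}.

\begin{itemize}
\item[(A1)] For large $j$, any compact subset of $\calM$ embeds in the smooth part of $\calX^j$ by a time-preserving map $\iota_j$ which is the identity at $t=0$. The pulled back metrics and time vector fields converge smoothly. If $R$ is bounded on a curve of finite length in $\calM_t$, or on a forward worldline over a finite time interval, then this curve has an endpoint in $\calM$.

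\item[(A2)] Suppose that $x\in M$ survives until $t_1$, and let $A<\infty$. The points of $B(x(t),A)$, $t\leq t_1$, at which $R$ is large enough have canonical neighbourhoods of any prescribed accuracy. For each $\Lambda$, the paths in $\calM_t$, $t\leq t_1$, which start at $x(t)$, have length at most $A$ and satisfy $R\leq\Lambda$, lie in a compact subset of $\calM$.
\end{itemize}

Each time slice of $\calX^j$ has one component $X_j(t)$ diffeomorphic to $X_j$, which we call the main component. The others are spheres. We use the surgery of \cite[Chapter 13]{MT}. Each cap is then the image of the neck it replaces under a map which does not increase distances and sends the far part of the neck to the tip. Send the ball beyond the neck to the tip as well. Following worldlines between surgeries, and applying these maps at surgeries, we obtain Lipschitz maps
\[
\Phi_{s,t}:X_j(s)\longrightarrow X_j(t),\qquad s\leq t,
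\]
which are homotopic to diffeomorphisms. In topological statements we identify $X_j(t)$ with $X_j$ by such a diffeomorphism.

The Hamilton--Ivey estimate holds on $\calX^j$ and on $\calM$. It gives $R\geq-3/2t$, and $K\geq-R/4-C/t$ for every sectional curvature $K$, with $C$ universal. Hence the area element of any tangent two-plane satisfies
\begin{equation}\label{eq:area}
\del_t\,dA=-\Big(\frac R2+K\Big)dA\leq\Big(\frac Ct-\frac R4\Big)dA.
\end{equation}
In particular, for a larger universal $C$,
\begin{equation}\label{eq:dilate}
\Phi_{s,t}\mbox{ multiplies areas by at most }(t/s)^C.
\end{equation}

It is convenient to set $\bar g=g/4t$ and $\tau=\frac14\log t$. Computing curvatures with respect to $\bar g$, we have $R\geq-6$ and
\begin{equation}\label{eq:norm}
\del_\tau\bar g=-2(\Ric+2\bar g),\qquad
(\del_\tau-\Delta+4)(R+6)=2|\Ric+2\bar g|^2 .
\end{equation}
A point $x$ is \emph{$r$-regular} if, with respect to $\bar g$, the ball $B(x,r)$ is relatively compact, $|\Rm|\leq r^{-2}$ there, and the injectivity radius at $x$ is at least $r$. Let $\rho(x)$ be the largest $r\leq1$ for which the sectional curvatures of $\bar g$ on $B(x,r)$ are at least $-r^{-2}$.

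We need three estimates of Perelman for $\calX^j$. The first two refer to $\bar g$ and $\tau$, and the third to $g$ and $t$.

\begin{itemize}
\item[(P1)] Given $w$ and $A$, there are $\bar r,\theta,C>0$ with the following property. If $r\leq\bar r$, the sectional curvatures on $B(x,r)$ are at least $-r^{-2}$, and $\vol B(x,r)\geq wr^3$, then $B(x,Ar)$ survives backwards for time $\theta r^2$ with $|\Rm|\leq Cr^{-2}$. Moreover, $\vol B(x,\rho(x))\geq w\rho(x)^3$ implies $\rho(x)\geq\bar\rho(w)>0$. (See \cite[6.3, 6.8, 7.3]{Pe2} and \cite[\S3.1]{Ba2}.)

\item[(P2)] Given $r$ and $A$, there is $r'>0$ such that if $x$ is $r$-regular, then every $y\in B(x,A)$ with $R(y)\leq0$ is $r'$-regular. (This is (P1) combined with \cite[6.3(a),(b)]{Pe2}, as in \cite[7.2]{Pe2}.)

\item[(P3)] Suppose that a ball $B(x,r)$ at time $t$ survives backwards for time $r^2\leq t-s$ with $|\Rm|\leq r^{-2}$. Suppose also that the points of a set of volume $v$ at time $s$ are joined to $x$ by spacetime curves of $\mathcal L$-length at most $L$. Then $\vol B(x,r)\geq\kappa r^3$, where $\kappa>0$ depends only on $v$, $L$ and positive upper and lower bounds for $t-s$. (See \cite[5.2, 5.3]{Pe2}, \cite[\S\S78--79]{KL1} and \cite[Theorem 8.1]{MT}.)
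\end{itemize}

The constants here do not depend on $j$, and those in (P1) and (P2) do not depend on the time. In the references, the estimates require a fine cutoff, a radius above the surgery scale, and a time which is large when the initial metric is normalized. All of this can be arranged for each $j$ separately, since we may normalize $X_j$ by an arbitrarily large factor. Thus each estimate holds for all large $j$, once we fix its parameters, a positive lower bound for $r$, and a compact range of times in $(0,\infty)$.

\section{The monotone quantity}
In this section $X=X_j(t)$, and all measurements are made with $\bar g$. A \emph{competitor} is a Lipschitz map $u:W\to X$, where $W$ is the disjoint union of $N$ and finitely many three-balls, such that $u|_N$ is homotopic to the inclusion. Let $a(u)$ be the area of $u|_{\del W}$, counted with multiplicity, and let $f_u(y)\in\ZZ$ be the degree of $u$ at $y\notin u(\del W)$. Define
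\[
\calF(u)=a(u)+\int_X|f_u|\,dV,\qquad F_j(\tau)=\inf_u\calF(u).
\]
The balls are included to absorb bubbles. The rate at which $F_j$ decreases will be measured by
\[
\delta_j(\tau)=\inf\Big\{a(u)+\int_X|f_u|\,(R+6)\,dV\ :\ \calF(u)\leq F_j(\tau)+1\Big\}\geq0.
\]

\begin{proposition}\label{pr:mono}
The function $F_j$ is nonincreasing. Between surgery times it is locally Lipschitz, and its upper right derivative is at most $-\frac34\delta_j$.
\end{proposition}

The boundary of a minimizer should have mean curvature at most $1$ and genus at most $1$, so that the Gauss--Bonnet theorem applies. The next lemma is the form of this statement that we need. In it, $K$ denotes the sectional curvature of $X$ in the tangent plane of the surface.

\begin{lemma}\label{le:GB}
There is a minimizing sequence $u_k$ for $\calF$ such that
\[
\liminf_{k\to\infty}\int_{\del W}\Big(K+\frac14\Big)\,dA_{u_k}\geq0.
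\]
\end{lemma}
\begin{proof}
A homotopy of $u|_{\del W}$ extends over a collar, and changes $f_u$ in $L^1$ by at most the volume which it sweeps out. Since $X$ is aspherical, a Lipschitz two-sphere in $X$ bounds a ball, and the degree $f$ of this ball depends only on the sphere. By the isoperimetric inequality in the universal cover, there are $C,\alpha>0$, depending on $X$, such that
\begin{equation}\label{eq:iso}
\int|f|\,dV\leq Cs^{3/2}\leq s/4\qquad\mbox{if the sphere has area }s\leq10\alpha .
\end{equation}
Suppose that we replace $u$ on a disk $D\subset\del W$ by a map $v$ with the same boundary values. Then $f_u$ changes by the degree of the ball bounded by $u|_D\cup v$. Alternatively, we can add this ball to $W$ and leave $f_u$ unchanged. We call this second operation splitting.

By (\ref{eq:iso}), discarding a ball of boundary area at most $\alpha$ does not increase $\calF$. The number of remaining balls in a minimizing sequence is bounded. Choose a minimizing sequence $u_k$ in which all balls have boundary area greater than $\alpha$, and in which their number is constant and as large as possible.

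From now on $u_k$ denotes the boundary map, which we may take to be smooth. Choose conformal structures for which the energy $E(u_k)=\frac12\int|du_k|^2$ exceeds $a(u_k)$ by $o(1)$. The tori are $\pi_1$-injective, so their conformal structures remain in a compact part of moduli space \cite{SY}. After reparametrizing and passing to a subsequence, we may therefore use one fixed structure. On each sphere, apply a M\"obius transformation so that the energy measure has its centre of mass at the origin. We may assume that $u_k\rightharpoonup u$ in $W^{1,2}$, and that the energy measures converge to $\frac12|du|^2+\mu$, with $\mu\geq0$.

First, every atom of $\mu$ has mass at most $\alpha$. Suppose that one had larger mass. By the Courant--Lebesgue lemma there are disks shrinking to it whose energies tend to its mass, and whose boundaries have images of length $o(1)$. Split along these disks, using maps $v$ of area $o(1)$. The new sequence is still minimizing, and the new sphere has area greater than $\alpha$. If the atom lies on a sphere, then it carries at most half of the energy of that sphere, so the part left behind also has area greater than $\alpha$. The number of balls has increased, which is a contradiction.

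Next, $\mu=0$. Around any point, almost every sufficiently small disk $D$ has the following properties along a subsequence: its limiting energy is less than $2\alpha$, $\mu(\del D)=0$, and $u_k|_{\del D}$ is bounded in $W^{1,2}$ and converges uniformly. Interpolating on a thin annulus, and using the density of smooth maps in $W^{1,2}$ in two dimensions, we find Lipschitz maps $v_k$ on $D$ with $v_k=u_k$ on $\del D$ and $E(v_k)\to E(u|_D)$. Replace $u_k|_D$ by $v_k$. Since $u_k$ is minimizing, (\ref{eq:iso}) gives
\[
\mu(D)\leq C\big(\mu(D)+2E(u|_D)\big)^{3/2},\qquad\mbox{and hence}\qquad
\mu(D)\leq C'E(u|_D)^{3/2}.
\]
Summing over covers by smaller and smaller disks with bounded overlap, we obtain $\mu=0$. Thus $u_k\to u$ strongly. The energy and area of $u$ agree, so $u$ is weakly conformal.

Now embed $X$ isometrically in a Euclidean space, with nearest point projection $\Pi$. For a smooth vector-valued function $\xi$, compare $u_k$ with $\Pi(u_k+s\xi)$ and let $k\to\infty$. In conformal coordinates this gives
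\[
E(u)\leq E\big(\Pi(u+s\xi)\big)+|s|\int|\langle\xi,u_x\times u_y\rangle|\,dx\,dy+O(s^2),
\]
where $\times$ is the cross product of $X$. The tension field of $u$ is therefore $h\,u_x\times u_y$ for a measurable function $h$ with $|h|\leq1$. By \cite{Ri}, $u$ is continuous, and it then lies in $W^{2,p}$ for all $p<\infty$. By the Hartman--Wintner theorem, its restriction to each component $\Sigma$ of $\del W$ is constant, or is a branched immersion with mean curvature $h$. In the latter case its Gauss curvature is at most $K+h^2/4$. The Gauss--Bonnet formula with branch points (see \cite{ET}) gives
\[
\int_\Sigma\Big(K+\frac14\Big)\,dA_u\geq2\pi\chi(\Sigma)\geq0.
\]
The left side is continuous under strong $W^{1,2}$ convergence, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:mono}]
Between surgeries, (\ref{eq:norm}) shows that for a fixed competitor
\[
\frac{d}{d\tau}\calF(u)=-\int_{\del W}\Big(\frac{R+6}{2}+K+1\Big)dA-\int_X|f_u|\,(R+6)\,dV .
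\]
Locally in $\tau$, the first two derivatives of $\calF(u)$ are bounded by $C\calF(u)$, with $C$ independent of $u$. So $F_j$ is locally Lipschitz, and its upper right derivative is at most the upper limit of this expression along any minimizing sequence. For the sequence of Lemma~\ref{le:GB}, that limit is at most $-\frac34\delta_j$.

If $t$ is a surgery time, the Lipschitz constant of $\Phi_{s,t}$ is at most $1+o(1)$ as $s\uparrow t$. Composition with $\Phi_{s,t}$ takes competitors to competitors and pushes $f_u$ forward as a current. Hence $F_j$ does not jump upwards.
\end{proof}

Choose $s_0>0$ so that $N$ survives in $\calM$ until time $s_0$. Testing with $\Phi_{0,s_0}|_N$ and using (A1), we find a constant $V$ such that
\begin{equation}\label{eq:V}
0\leq F_j\leq V\qquad\mbox{for all }t\geq s_0\mbox{ and all large }j.
\end{equation}

\section{Essential loops and long-time existence}
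A minimizing sequence for $\calF$ might occupy quite different regions at nearby times. We therefore look for a region which no competitor can avoid. Call a loop in $X=X_j(t)$ \emph{essential} if it is not freely homotopic to a loop disjoint from $N$. Call a connected set essential if it contains an essential loop. We continue to use the metric $\bar g$.

\begin{lemma}\label{le:block}
If $u$ is a competitor and $\gamma$ is an essential loop disjoint from $u(\del W)$, then $f_u=1$ on $\gamma$.
\end{lemma}
\begin{proof}
The lifts of $\del N$ are planes which cut the universal cover $\tilde X$ in the pattern of a tree. Let $\tilde N$ be the preimage of $N$. A lift $\tilde\gamma$ of $\gamma$ is a proper line, invariant under a deck transformation which we also call $\gamma$. Since the loop is essential, $\gamma$ fixes no vertex of the tree which lies outside $\tilde N$. Hence it either translates along an axis of the tree, or stabilizes a component $\tilde N_0$ of $\tilde N$ and is loxodromic in the corresponding copy of $\pi_1H$. In both cases no nontrivial power of $\gamma$ stabilizes a plane. So both ends of $\tilde\gamma$ eventually leave any bounded neighbourhood of any given plane.

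For a plane $P$, let $s^0_P$ be the characteristic function of the side of $P$ containing the adjacent component of $\tilde N$. Lift the homotopy from the inclusion to $u|_N$. Let $s_P$ be the sum of $s_P^0$ and the degree of the resulting homotopy of $P$. Then $s_P$ is constant on $\tilde\gamma$, and it equals $s^0_P$ outside a bounded neighbourhood of $P$. Consequently the two ends of $\tilde\gamma$ lie on the same side of every plane. This rules out a translation, and shows that $s_P(\tilde\gamma)=s^0_P(\tilde N_0)$.

The degree of a lifted ball has compact support and is constant on $\tilde\gamma$, so it vanishes there. Thus for $x\in\tilde\gamma$,
\[
f_u(x)=1_{\tilde N}(x)+\sum_P\big(s_P(x)-s_P^0(x)\big)
=1_{\tilde N}(x)+\sum_P\big(s^0_P(\tilde N_0)-s_P^0(x)\big).
\]
On crossing $P$, the functions $1_{\tilde N}$ and $s_P^0$ jump by the same amount. Following a path from $x$ to $\tilde N_0$, we see that the right side equals $1$.
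\end{proof}

\begin{lemma}\label{le:most}
Let $Z\subset X$ be an essential set of $r$-regular points, and let $u$ be a competitor. Let $a_Z$ be the area of the part of $u|_{\del W}$ which lies within distance $r$ of $Z$. Then for each $x\in Z$, the proportion of $B(x,r/100)$ on which $f_u\neq1$ is at most $C(r)\,a_Z$.
\end{lemma}
\begin{proof}
Extend $\{x\}$ to a maximal $r/100$-separated set $\{x_i\}$ in $Z$. Choose points $y_i\in B(x_i,r/100)$ independently and uniformly. Join $y_i$ to $y_k$ by a minimizing geodesic whenever $d(x_i,x_k)<r/20$. The resulting graph is connected, and each loop in $Z$ is homotopic to a loop in it.

By the area formula, applied separately to the two halves of an edge, the probability that $y_iy_k$ meets $u(\del W)$ is at most $C(r)$ times the area of $u|_{\del W}$ in $B(x_i,r/5)$. These balls have bounded overlap, and the graph has bounded valence. So outside an event of probability $C(r)a_Z$, the whole graph misses $u(\del W)$. In that case $f_u=1$ on the graph, by Lemma~\ref{le:block}.
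\end{proof}

Such sets $Z$ always exist.

\begin{lemma}\label{le:thick}
There is a universal $r_0>0$ such that, for each $t>0$ and all large $j$, the manifold $X_j(t)$ contains an essential set of $r_0$-regular points.
\end{lemma}
\begin{proof}
By the Margulis lemma \cite{KW}, there is a universal $\e<1/100$ such that the image of $\pi_1B(x,\e\rho(x))$ in $\pi_1X$ is virtually nilpotent. Take a maximal disjoint family of balls $B(x_i,\e\rho_i/4)$, where $\rho_i=\rho(x_i)$, and set $B_i=B(x_i,\e\rho_i)$. Since $\rho$ is $1$-Lipschitz, the balls $B(x_i,2\e\rho_i/3)$ cover $X$. By volume comparison, each $B_i$ meets a bounded number of the others.

Call $B_i$ thick if $\vol B(x_i,\rho_i)\geq w\rho_i^3$, and thin otherwise, where $w$ is chosen below. Let $U_1,\ldots,U_m$ be the components of the union of the thick balls. By (P1) and the Cheeger--Gromov--Taylor injectivity radius estimate, their points are $r_0$-regular for some $r_0=r_0(w)$. We claim that one of them is essential.

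Cover $X$ by the $U_k$ and the thin balls. The functions $(1-d(x_i,\cdot)/\e\rho_i)_+$ give a partition of unity, and hence a map to the nerve which is $C/\rho_i$-Lipschitz on $B_i$. Each simplex of positive dimension has a thin vertex. It is therefore a face of boundedly many simplices, and the part of $X$ which is mapped into its interior has image of three-volume at most $Cw$.

Project radially from well-chosen points in the simplices of dimension at least four, starting from the top dimension. As in the Federer--Fleming deformation theorem, this multiplies the volume bound by a universal constant. If $w$ is small, the resulting map misses a point in each three-simplex, and we can project once more. The preimages of the open stars then refine our cover and have multiplicity at most three.

Since $\pi_1X$ is residually finite \cite{He}, there is a finite cover $X'$ containing a lift $N'$ of $N$ whose horospherical boundary tori have no closed geodesic of length at most $2\pi$. Let $Q$ be obtained by coning off each boundary torus of $N'$. By \cite{FM}, $Q$ is aspherical and its fundamental class has positive simplicial norm. Collapsing the complement of $N'$ to a point produces a space homotopy equivalent to the wedge of $Q$ with some circles. This gives a map $X'\to Q$ of degree one, which kills every loop that can be homotoped off $N'$.

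Suppose that no $U_k$ is essential. Lifting the refined cover to $X'$, we obtain a cover of multiplicity at most three in which every component of every set has amenable image in $\pi_1Q$. By Gromov's amenable reduction lemma (\cite[\S3]{Gr}, \cite[Corollary 5]{Al}), the image of $[X']$ in $H_3(Q)$ then has norm zero. This is a contradiction.
\end{proof}

We must now show that these sets are not lost as $j\to\infty$. The reason is that they contain a definite amount of the area of a spine of $N$, while the points which do not survive lose all their area. The next lemma refers to the metric $g$.

\begin{lemma}\label{le:die}
If the worldline of $x\in M$ is defined precisely on $[0,T)$, where $T<\infty$, then $\int_0^TR(x(t))\,dt=\infty$.
\end{lemma}
\begin{proof}
The function $R(x(t))$ is bounded below, and by (A1) it is unbounded above. Suppose that its integral is finite. It suffices to show that $|\del_tR|\leq CR^2$ at $x(t)$ whenever $R(x(t))$ is large, for then $\log R$ is bounded above.

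Let $t_k\to T$ with $R(x(t_k))\to\infty$. Let $x_k$ be the image of $x(t_k)$ in $\calX^{j_k}$. Let $r_k$ be the supremum of the radii $r$ for which $B(x_k,r)$ survives backwards for time $r^2$ with $|\Rm|\leq r^{-2}$, and call this parabolic ball $P_k$. Then $r_k\to0$. For fixed $k$, the radius stays bounded below as $j_k\to\infty$. We can thus choose $j_k$ so large that (P1) and (P3) apply at this scale, and that the worldline up to time $t_k$ is well approximated.

Fix a small compact neighbourhood $B$ of $x$, and $s>0$ such that $B$ survives until $2s<T$. Join the points of $B(s)$ to $x(2s)$ by curves of bounded speed, and continue along the worldline of $x$. By hypothesis these curves have uniformly bounded $\mathcal L$-length. So (P3) gives $\vol B(x_k,r_k)\geq\kappa r_k^3$.

Apply (P1) at each time of $P_k$, with a radius comparable to $r_k$. After rescaling by $r_k^{-2}$, a subsequence of the flows converges smoothly up to the boundary of $P_k$. The limit has nonnegative curvature by the Hamilton--Ivey estimate, and it is not flat because $r_k$ is maximal. By the strong maximum principle, its scalar curvature is positive at the limit of $x_k$. Hence $|\del_tR|/R^2$ is bounded along the subsequence, as required.
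\end{proof}

\begin{proposition}\label{pr:tight}
Fix $t\geq s_0$ and $r>0$. For infinitely many $j$, let $Z_j\subset X_j(t)$ be an essential set of $r$-regular points. Then some $x\in N$ survives in $\calM$ until time $t$ and satisfies $d_{\bar g}(\iota_jx(t),Z_j)<2r$ along a subsequence.
\end{proposition}
\begin{proof}
Let $q:N\to S$ be a piecewise smooth deformation retraction onto a two-dimensional spine. The competitor $u_j=\Phi_{0,t}\circ q$ has $f_{u_j}=0$ almost everywhere. Let $J_j$ be its area density on $\del N$, and let $G_j\subset\del N$ be the set of points which it sends within distance $r$ of $Z_j$. By Lemma~\ref{le:most},
\[
\int_{G_j}J_j\geq c>0 .
\]
By (\ref{eq:dilate}) and the smooth convergence on $N$ up to time $s_0$, the $J_j$ are uniformly bounded.

Let $O\subset\del N$ be the open set of points $p$ such that $q(p)$ survives until $t$. Suppose that $p\notin O$, so that the worldline of $q(p)$ ends at a time $T\leq t$. For $s_0<s<T$, (\ref{eq:dilate}) bounds $\limsup_jJ_j(p)$ by a constant times the corresponding density in $\calM_s$. This tends to zero as $s\uparrow T$, by (\ref{eq:area}) and Lemma~\ref{le:die}. So $J_j\to0$ almost everywhere outside $O$.

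By dominated convergence, there is a compact set $O'\subset O$ which for large $j$ contains a point $z_j\in G_j$ with $J_j(z_j)>0$. A neighbourhood of $q(O')$ survives in $\calX^j$ until time $t$. Near each of its points, $\Phi_{0,t}$ either follows worldlines or is constant, and the second case is excluded at $q(z_j)$. Any limit point $x$ of the $q(z_j)$ has the required property.
\end{proof}

Lemma~\ref{le:thick} and Proposition~\ref{pr:tight} together prove Theorem~\ref{th:exist}.

\section{Convergence}
We first show that essential sets become hyperbolic, then follow one of them for all time, and finally identify the limit. Unless stated otherwise we use $\bar g$, and label slices by $\tau$.

By (\ref{eq:V}) and Helly's theorem, we may assume that $F_j$ converges pointwise to a bounded monotone function. Hence there is a function $J(\tau)$ with the following property. If $\tau_k\to\infty$ and $j_k\geq J(\tau_k)$, then
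\begin{equation}\label{eq:late}
F_{j_k}(\tau_k-1)-F_{j_k}(\tau_k+1)\to0,
\end{equation}
and for any fixed parameters, (P1) and (P2) hold on $[\tau_k-1,\tau_k+1]$ when $k$ is large.

\begin{proposition}\label{pr:hyp}
For such $\tau_k$ and $j_k$, and fixed $r>0$, let $Z_k\subset X_{j_k}(\tau_k)$ be essential sets of $r$-regular points, and let $x_k\in Z_k$. Then the following hold along a subsequence. The manifolds $(X_{j_k}(\tau_k),x_k)$ converge smoothly to a complete hyperbolic manifold of volume at most $V+1$, and the $Z_k$ have bounded diameter. For each $A$, the ball $B(x_k,A)$ survives until $\tau_k+1$ when $k$ is large, and the metrics on it converge to the same limit, uniformly on $[\tau_k,\tau_k+1]$.
\end{proposition}
\begin{proof}
By (\ref{eq:late}) and Proposition~\ref{pr:mono}, there are times $\tau_k'\leq\tau_k$ with $\tau_k-\tau_k'\to0$, and competitors $u_k$ at these times, such that
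\[
\calF(u_k)\leq V+1,\qquad a(u_k)+\int|f_{u_k}|\,(R+6)\,dV\to0 .
\]
By (P1), regular points have backward parabolic neighbourhoods of definite size and bounded curvature. Passing between $\tau_k$ and $\tau'_k$ therefore changes the geometry near them by $o(1)$. Lemma~\ref{le:most} shows that $f_{u_k}\to1$ in measure on a fixed ball around $x_k$. It follows that $R(x_k)\to-6$.

Fix $A$, and suppose that $R(y_k)\to-6$ for some $y_k\in B(x_k,A)$. By (P2) and (P1), the flows subconverge on backward parabolic neighbourhoods of $y_k$ whose size depends only on $r$ and $A$. In the limit, $R+6$ is nonnegative and vanishes at the centre. The strong maximum principle applied to (\ref{eq:norm}) gives $\Ric=-2\bar g$ on the whole neighbourhood. A bounded number of such steps reaches every point of $B(x_k,A)$. We obtain a complete hyperbolic limit $H'$.

Applying Lemma~\ref{le:most} to $Z_k\cup B(x_k,A)$, we see that $f_{u_k}\to1$ in measure on $B(x_k,A)$. Hence $\vol H'\leq V+1$. The injectivity radius of $H'$ then tends to zero at infinity. Since $Z_k$ is connected and consists of $r$-regular points, it has bounded diameter.

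For the last assertion, take $A$ so large that $U_k=B(x_k,A)$ contains the unit neighbourhood of $Z_k$. Let $[\tau_k,\tau_k'']$ be the longest subinterval of $[\tau_k,\tau_k+1]$ on which $\overline{U_k}$ survives with $|\Ric+2\bar g|\leq1$. Surgery does not affect points of bounded curvature, so only the inequality can fail. On this interval the metrics on $U_k$ are uniformly equivalent, and $Z_k$ remains an essential set of uniformly regular points. What we have already proved thus applies at any sequence of times in these intervals. So $\Ric+2\bar g\to0$ on $U_k\times[\tau_k,\tau_k'']$, together with all its derivatives. It follows that $\tau''_k=\tau_k+1$ for large $k$, and that the metrics change by $o(1)$.
\end{proof}

Call a compact connected set $Z\subset\calM_\tau$ essential if $\iota_j(Z)$ is an essential subset of $X_j(\tau)$ for infinitely many $j$. Proposition~\ref{pr:hyp} also holds for essential sets $Z_k\subset\calM_{\tau_k}$ of $r$-regular points. Indeed, it applies to $\iota_{j_k}(Z_k)$ for every choice of sufficiently large $j_k$ for which these sets are essential. For fixed $A$ and large $k$, the curvature bounds therefore hold for infinitely many $j$. By (A1), the corresponding balls in $\calM$ are relatively compact and survive for unit time, and the convergence passes to them.

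\begin{proposition}\label{pr:persist}
There is a finite volume hyperbolic manifold $H'$, and a smooth family of embeddings $\phi_t$ of cores exhausting $H'$, which satisfies (\ref{eq:conv}) with $H'$ in place of $H$. The image of some fixed core is essential at arbitrarily large times.
\end{proposition}
\begin{proof}
Choose $r_1\leq r_0/4$ so small that, in every orientable hyperbolic three-manifold of finite volume, the $2r_1$-regular points form a nonempty connected set which carries the fundamental group. This is possible by the Margulis lemma. In this proof, a good set is an essential set of $r_1$-regular points in $\calM$.

Good sets exist at every large time $\tau$. To see this, take $Z_j$ from Lemma~\ref{le:thick}. By Proposition~\ref{pr:hyp}, for large $j$ these sets have diameter at most some $D$, and the curvature is bounded on their $(2D+5)$-neighbourhoods. Let $x$ be given by Proposition~\ref{pr:tight}. By (A1), the ball $B(x(\tau),D+2)$ is relatively compact in $\calM_\tau$. Its image contains $Z_j$ along a subsequence. A small closed neighbourhood of a Hausdorff limit of the sets $\iota_j^{-1}(Z_j)$ is good.

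Next, there is a $D'$ such that, for large $\tau$, each good set $Z\subset\calM_\tau$ survives until $\tau+1$ and then lies within distance $D'$ of a good set. If not, apply Proposition~\ref{pr:hyp} to a sequence of counterexamples $Z_k$. They lie in the image of a fixed core of the limit. Each loop in this core is homotopic, within the core, into the set of $2r_1$-regular points. The image of that set at time $\tau_k+1$ is therefore good, which is a contradiction. By induction we obtain good sets $Z_n\subset\calM_{\tau_n}$, where $\tau_{n+1}=\tau_n+1$, such that $Z_{n+1}$ is within distance $D'$ of $Z_n(\tau_{n+1})$.

The orientable hyperbolic three-manifolds of volume at most $V+1$ form a countable compact metrizable space in the geometric topology \cite{Th}. By Proposition~\ref{pr:hyp} we can choose elements $H^n$ of this space which approximate $\calM_{\tau_n}$ on larger and larger neighbourhoods of $Z_n$. The last assertion of that proposition shows that the distance from $H^n$ to $H^{n+1}$ tends to zero. The set of limit points of $H^n$ is thus connected. Being countable, it consists of a single manifold $H'$.

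We now have almost isometric embeddings $\psi_n$ of exhausting cores of $H'$ into $\calM_{\tau_n}$, with $Z_n$ in the image of a fixed core. They remain almost isometric when carried along worldlines for unit time. The transition maps from $\psi_n$ to $\psi_{n+1}$ approach the isometry group of $H'$. Composing the $\psi_n$ successively with isometries, we arrange that they approach the identity. Interpolation over each interval $[\tau_n,\tau_{n+1}]$ gives $\phi_t$.
\end{proof}

It remains to show that $H'=H$. A priori, $H'$ could be the complement of a link in $H$ whose meridians bound disks in $X_j$ only of area tending to infinity with $j$. The next lemma excludes this. It refers to the metric $g$. If $x\in M$ survives until $t_1$, let $\calM^x$ be the union of the components of $\calM_t$ containing $x(t)$, for $0\leq t\leq t_1$. This set is open in $\calM_{[0,t_1]}$.

\begin{lemma}\label{le:loops}
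Every loop in $\calM_{t_1}$ based at $x(t_1)$ is homotopic in $\calM^x$ to a loop in $M$, with the base point moving along the worldline of $x$.
\end{lemma}
\begin{proof}
We move the loop backwards in time, shortening it as we go. Let $\ell$ be its length. By the second variation estimate \cite[8.3(b)]{Pe1}, the length of a locally minimizing geodesic loop at $x(t)$ has time derivative at least $-C_1$. The constant $C_1$ depends only on the geometry near the worldline of $x$. Put $A=4(\ell+C_1t_1+1)$.

At points with canonical neighbourhoods, $|\Rm|\leq CR$, $|\del_tR|\leq CR^2$ and $|\del_t^2R|\leq CR^3$, with $C$ universal. Fix $c>0$ small in terms of $C$, and let $\e=c/20$. By (A2) we can choose $\Lambda$, much larger than the curvature on the loop and on the worldline, so that every point $y\in B(x(t),A+1)$ with $R(y)\geq\Lambda/4$ is the centre of a very accurate neck or of a cap \cite[\S2]{La}.

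At the centre of a neck we have $\del_tR\geq R^2/2$, and $R$ varies by a factor less than $1+\e$ on the central sphere. A cap is a ball, because the slices of $\calX^j$ contain no projective planes. A path which enters a cap, passes through its centre $y$ and leaves again can be shortened by at least $R(y)^{-1/2}$.

By completeness, the balls $B(x(t),A+1)$ have bounded curvature for small $t$. Using the Hamilton--Ivey estimate for the other times, and increasing $\Lambda$, we have $|\Rm|\leq C\Lambda$ at the points of these balls where $R\leq3\Lambda$. The derivative bounds and (A2) now give:
\begin{itemize}
\item[$(*)$] A path from $x(s)$ of length at most $A/2$, on which $R\leq2\Lambda$, survives at all times in $[0,t_1]$ within $c/\Lambda$ of $s$. During this time its length at most doubles, and $R\leq3\Lambda$ on it.
\end{itemize}

Suppose that at time $t$ we have reached a loop $\gamma$ of length at most $\ell+C_1(t_1-t)$, on which $R\leq(1+\e)\Lambda$, and whose points with $R\geq\Lambda/2$ are centres of necks. This holds at $t=t_1$. We show that the same can be achieved at time $t'=t-c/\Lambda$. If $t'\leq0$, then $(*)$ finishes the proof.

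By $(*)$, $\gamma$ survives on $I=[t',t]$. At a point of $\gamma$ with $R\geq\Lambda/2$, Taylor's formula shows that $R$ drops by at least $(t-s)\Lambda^2/16$ on going back to time $s\in I$. At the other points it remains below $\Lambda$. So $R\leq(1+\e)\Lambda$ on each $\gamma(s)$, and $R\leq\Lambda$ on $\gamma(t')$.

Let $\ell(s)$ be the infimum of the lengths of the based loops in $\calM_s$ which are homotopic to $\gamma$ in the slab $\calM^x_I$. Let $m(s)$ be the larger of $\Lambda$ and $\max_{\gamma(s)}R$. We claim that $R<(1+\e)m(s)$ on any loop which nearly attains $\ell(s)$.

If not, let $y$ be the first point of such a loop at which equality holds. Lift the loop to the universal cover of the slab, where it is almost a shortest path in its time slice. So $y$ is not the centre of a cap, and hence is the centre of a neck. For the same reason, the path crosses this neck from one end to the other and never returns to its central sphere $\Sigma$. By $(*)$, $\Sigma$ sweeps out a properly embedded copy of $S^2\times I$. The path has odd intersection number with this hypersurface. The lift of $\gamma(s)$ has the same endpoints, so it must meet $\Sigma$. But $R>m(s)$ on $\Sigma$, and the claim follows.

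By (A2), $\ell(s)$ is therefore attained. The minimizers survive on $I$ with bounded curvature, by $(*)$, so $\ell(s)$ is Lipschitz. Its derivative is at least $-C_1$ almost everywhere. The minimizer at time $t'$ thus has length at most $\ell+C_1(t_1-t')$. It satisfies $R\leq(1+\e)\Lambda$ and passes through the centre of no cap. This completes the inductive step, and finitely many steps bring us to $t=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Take $H'$ and $\phi_t$ from Proposition~\ref{pr:persist}. Fix a core $N'$ of $H'$ and a large time $t_1$ at which $\phi_{t_1}(N')$ is essential. Restrict to those $j$ for which
\[
e_j=\iota_j\circ\phi_{t_1}:N'\longrightarrow X_j(t_1)
\]
has essential image. By Proposition~\ref{pr:tight}, applied with a small $r$, some $x\in M$ survives until $t_1$ and arrives in the component of $\calM_{t_1}$ which contains $\phi_{t_1}(N')$. Use $x(t_1)$ as a base point. By Lemma~\ref{le:loops}, the images of generators $b_1,\ldots,b_m$ of $\pi_1N'$ are homotopic in $\calM^x$ to loops $b_1^0,\ldots,b_m^0$ in $M$. Applying $\iota_j$ and the maps $\Phi_{t,t_1}$ to these homotopies, we see that $e_j(b_i)$ represents $b_i^0$ in $\pi_1X_j$ for all large $j$.

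We claim that $e_j$ is $\pi_1$-injective for these $j$. Suppose that a nontrivial element, written as a word in the $b_i$, is killed by one of the $e_j$. The same word in the $b_i^0$ is then trivial in $X_j$, and so, by applying $p_j$, it is trivial in $M$.

Represent this element by a small embedded perturbation $c$ of a closed geodesic of $H'$, or of a short horocycle if the element is parabolic. By (\ref{eq:conv}), we may choose $c$ and $t_2\geq t_1$ so that
\[
\int_{\phi_t\circ c}\big(|k|+|v|\big)<\pi/2\qquad\mbox{for all }t\geq t_2,
\]
where $k$ is the geodesic curvature and $v$ is the velocity, both with respect to $\bar g$ and $\tau$.

The loop $\phi_{t_2}\circ c$ bounds a disk in $\calM$, made from the family $\phi_t\circ c$, the homotopies above and a disk in $M$. Push this disk slightly into $\{t>0\}$, transfer it to $\calX^j$, and project it to $X_j(t_2)$ by the maps $\Phi_{t,t_2}$. By (\ref{eq:dilate}), its image has area at most some $A_0$ independent of $j$.

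Now we can use Hamilton's argument (\cite{Ha}, see also \cite[\S91]{KL1}). Let $A_j(\tau)$ be the least area of a disk in $X_j(t)$ spanning $\iota_j\phi_t\circ c$. It does not jump upwards at surgeries. Between them, the Gauss--Bonnet formula for a minimizing disk bounds its upper right derivative by
\[
-\int\Big(\frac{R+6}{2}+K+1\Big)dA+\int_\del|v|\ \leq\ -2\pi+\int_\del\big(|k|+|v|\big)\ \leq\ -\pi .
\]
This holds on any fixed time interval starting at $t_2$, provided $j$ is large. On an interval of $\tau$-length greater than $A_0/\pi$ it is absurd, and the claim follows.

Fix one large $j$. Both $e_j(N')$ and $N$ are $\pi_1$-injective hyperbolic submanifolds of the closed irreducible manifold $X_j$, so each is isotopic to a piece of its torus decomposition. If these pieces were different, $e_j(N')$ could be isotoped off $N$ and would not be essential. They therefore coincide.

By Mostow--Prasad rigidity, the resulting isomorphism $\pi_1N'\cong\pi_1N$ is induced by an isometry, which we use to identify $H'$ with $H$. This gives (\ref{eq:conv}). Finally, let $c$ be a loop in $N$. Then $\phi_t\circ c$ is homotopic in $\calM$ to a word in the $b_i^0$. That word is freely homotopic to $c$ in $X_j$, and hence, by applying $p_j$, in $M$.
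\end{proof}

\end{document}
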